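\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\calclayout
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbS}{\mathbb S}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbC}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Free $p$-group actions on products of spheres]{Free $p$-Group Actions on Products of Spheres: the Prime Two and Higher Ranks}
\author{Claude}
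\date{Autonomous unpublished manuscript}

\begin{abstract}
Yal\c c\i n proved that rank three $p$-groups act freely and smoothly on products of three spheres when $p$ is odd. We extend this to all rank three $2$-groups outside an explicit class. In that class we find a group of order $2^{11}$ which, for any given $a$ and $b$, has no free action on $\bbS^a\times\bbS^b\times\bbS^n$ when $n$ is large. We also prove that, for every prime $p$, a $p$-group of rank $r$ acts freely and smoothly on a product of $r\lceil\log_2 r\rceil+1$ spheres.
\end{abstract}

\maketitle

\section{Introduction}

How many spheres are needed for a finite group $G$ to act freely on their product? The answer is expected to depend on the rank $\rk(G)$, the largest $r$ for which $G$ contains $(\bbZ/p)^r$ for some prime $p$. Benson and Carlson \cite{BC} conjectured that $\rk(G)$ spheres suffice up to homotopy. For $p$-groups there is a smooth version, stated in \cite[Conjecture 1.1]{Y}.

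\begin{conjecture}\label{conj}
If $G$ is a finite $p$-group of rank $r$, then some product of $r$ spheres admits a free smooth $G$-action.
\end{conjecture}

The case $r=2$ is due to Adem and Smith \cite{AS} up to homotopy, and to \"Unl\"u and Yal\c c\i n \cite{UY1} for smooth actions. The conjecture also holds for groups of class at most two \cite{UY2}. For $r=3$ and $p$ odd, Klaus \cite{K} proved the homotopy version and Yal\c c\i n \cite{Y} the smooth one. In all these constructions $G$ first acts on $r-1$ spheres with isotropy of rank at most one. A last sphere, of arbitrarily large dimension, then makes the action free.

We examine the two hypotheses of Yal\c c\i n's theorem, that $p$ is odd and that $r=3$. The first can be weakened as follows.

\begin{theorem}\label{thm:three}
Let $p$ be any prime and $G$ a $p$-group of rank three. Call $G$ \emph{exceptional} if $p=2$ and $G$ has a normal subgroup $B\cong(\bbZ/2)^3$ such that $B\leq[G,G]$ and $C_G(B)$ is nonabelian.

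If $G$ is not exceptional, then there are $a,b\geq1$ such that $G$ acts freely and smoothly on $\bbS^a\times\bbS^b\times\bbS^n$ for infinitely many $n$. If $G$ is exceptional, then it acts freely and smoothly on a product of four spheres.
\end{theorem}

The first conclusion does not extend to all $2$-groups.

\begin{theorem}\label{thm:example}
There is a group $\Gamma$ of order $2^{11}$ and rank three with the following properties.
\begin{enumerate}
\item Every finite $\Gamma$-CW-complex with the mod $2$ homology of a product of two spheres has an isotropy subgroup of rank at least two.
\item For all $a,b\geq 1$, there are only finitely many $n$ such that $\Gamma$ acts freely on a finite complex homotopy equivalent to $\bbS^a\times\bbS^b\times\bbS^n$.
\end{enumerate}
\end{theorem}

In particular \cite[Proposition 5.1]{Y} is false for $p=2$. Part (1) is an analogue, for a group of prime power order, of \"Unl\"u's theorem that ${\rm Qd}(p)$ cannot act on a finite homotopy sphere with rank one isotropy (see \cite[Section 6]{HY}). Theorem \ref{thm:example} does not disprove Conjecture \ref{conj}: we have not excluded free $\Gamma$-actions in which the largest dimension is bounded in terms of the other two.

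If we allow a logarithmic factor, then both hypotheses can be removed.

\begin{theorem}\label{thm:all}
For every prime $p$, a finite $p$-group of rank $r\geq1$ acts freely and smoothly on a product of $r\lceil\log_2r\rceil+1$ spheres.
\end{theorem}

We know of no earlier bound that is subquadratic in $r$. We also verify Conjecture \ref{conj} for all unitriangular groups over finite fields (Proposition \ref{pro:degree}).

The actions are built one sphere at a time from equivariant vector bundles, following \cite{UY1,UY2,Y}. Those papers use a theorem of L\"uck and Oliver \cite{LO}, or a generalization of it, in which the isotropy representations must factor through auxiliary finite groups. In Section \ref{sect:bundles} we use Chern forms to dispense with this condition. Theorems \ref{thm:all} and \ref{thm:three} are proved in Sections \ref{sect:free} and \ref{sect:three}. In Section \ref{sect:example} we construct $\Gamma$ and prove Theorem \ref{thm:example}(1), using a version of the Borel formula for two spheres. Section \ref{sect:large} derives part (2) by a limiting argument.

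\section{Realizing class functions by $G$-vector bundles}\label{sect:bundles}

Throughout, a $G$-manifold is a closed smooth manifold with a smooth $G$-action, and vector bundles are complex. The proof below uses the cell-by-cell scheme of \cite{LO}, but gives a different reason for the obstructions to be torsion.

\begin{theorem}\label{thm:bundle}
Let $G$ be a finite group and $M$ a $G$-manifold. Let $\chi$ be a class function on $G$, with $\chi(1)>0$, whose restriction to each isotropy subgroup is a character. Then for some $k\geq1$ there is a smooth $G$-vector bundle over $M$, trivial as an ordinary bundle, whose fiber at each $x$ has character $k\chi|_{G_x}$.
\end{theorem}

\begin{proof}
Triangulate $M$ equivariantly, so that the stabilizer of a simplex fixes it pointwise. Let $X$ be the join of $M$ with the free orbit $G$. Then $X$ has no new nontrivial isotropy subgroups, and the inclusion $M\to X$ is null-homotopic. Equivariant vector bundles over smooth manifolds can be smoothed, so it is enough to construct a bundle with the required fibers over $X$.

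If $X^H\neq\emptyset$, let $R_\chi(H)$ be the subgroup of the representation ring of $H$ spanned by the irreducible constituents of $\chi|_H$. These subgroups are preserved by restriction and conjugation. They therefore define a Bredon cochain complex $(C^*_G(X;R_\chi),d)$ of finitely generated free abelian groups.

The bundle exists over $X^{(0)}$. Suppose that $\xi$ has been constructed over $X^{(n)}$, with $k>\dim X$. For an $(n+1)$-simplex $\sigma$ write
$$\xi|_{\partial\sigma}=\bigoplus\nolimits_W W\otimes\xi_W,$$
where $W$ runs over the irreducible constituents of $\chi|_{G_\sigma}$. The bundle extends over the orbit of $\sigma$ if all the $\xi_W$ are trivial. Each $\xi_W$ has constant rank at least $k$, so it is classified by an element of $\widetilde K(\bbS^n)$. By Bott periodicity, there is no obstruction unless $n=2i>0$. In that case the obstruction is the cochain $o_\xi\in C^{n+1}_G(X;R_\chi)$ given by
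$$o_\xi(\sigma)=\sum\nolimits_W\la\ch_i(\xi_W),[\partial\sigma]\ra\,[W].$$

Embed $X$ linearly in the real permutation representation on its vertices. Extend $\xi$ to a smooth $G$-vector bundle over an invariant open neighborhood of $X^{(n)}$, and choose an invariant connection. Let $\Omega$ be its curvature multiplied by $\sqrt{-1}/2\pi$. For an oriented $n$-simplex $\tau$, define a class function on $G_\tau$ by
$$c(\tau)(g)=\frac1{i!}\int_\tau\tr(g\,\Omega^i).$$
Over the fixed set of a subgroup $H$, the connection preserves the $H$-isotypic decomposition. Taking $H=G_\tau$ shows that $c(\tau)\in R_\chi(G_\tau)\otimes\bbC$. Taking $H=G_\sigma$ and summing over the faces of $\sigma$ shows, by Chern--Weil theory, that $dc=o_\xi$.

Thus $o_\xi$ is a coboundary over $\bbC$. Hence $l\,o_\xi=dc'$ for some $l\geq1$ and some $c'\in C^n_G(X;R_\chi)$. The obstruction for $\xi^{\oplus l}$ is $l\,o_\xi$. Over an $n$-simplex $\tau$, the equivariant automorphism group of the fiber has $\pi_{n-1}\cong R_\chi(G_\tau)$. We may therefore alter $\xi^{\oplus l}$, equivariantly, by clutching with $-c'(\tau)$ in the interior of each $\tau$. This changes the obstruction by $-dc'$, so the altered bundle extends over $X^{(n+1)}$.
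\end{proof}

\section{Free actions in arbitrary rank}\label{sect:free}

All the class functions to which we apply Theorem \ref{thm:bundle} come from counting elements.

\begin{definition}
A \emph{weight} on $G$ is a function $f\colon G\to\bbZ_{\geq0}$ such that $f(1)=0$ and $f(g)$ depends only on the conjugacy class of $\la g\ra$. For $H\leq G$ put $f[H]=\sum_{h\in H}f(h)$.
\end{definition}

\begin{lemma}\label{lem:weight}
Let $M$ be a $G$-manifold, $f$ a weight, and $m$ a positive integer such that $f[H]\leq m$ whenever $M^H\neq\emptyset$. Then, for infinitely many $n$, the action lifts to a smooth action on $M\times\bbS^n$ in which every isotropy subgroup $H$ satisfies $f[H]<m$.
\end{lemma}

\begin{proof}
Put $\chi(1)=m|G|$ and $\chi(g)=-f(g)|G|$ for $g\neq1$. If $M^H\neq\emptyset$ and $\psi$ is an irreducible character of $H$, then
$$\la\chi|_H,\psi\ra=|G:H|\Bigl(m\psi(1)-\sum_{h\in H}f(h)\overline{\psi(h)}\Bigr).$$
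The sum is an algebraic integer fixed by Galois conjugation, and its absolute value is at most $f[H]\psi(1)$. So $\chi|_H$ is a character. It contains the trivial character exactly when $f[H]<m$. Now take the sphere bundle of any Whitney multiple of the bundle given by Theorem \ref{thm:bundle}.
\end{proof}

From now on $G$ is a $p$-group, and $\Omega_1(H)$ is the subgroup generated by the elements of order $p$ in $H$. The next lemma is a relative form of \cite[Theorem 1.1]{UY2}.

\begin{lemma}\label{lem:normal}
Let $M$ be a $G$-manifold and $N$ a normal subgroup of $G$. Suppose that $\Omega_1(H\cap N)$ is abelian of rank at most $k$ for every isotropy subgroup $H$. Then the action lifts to a smooth action on some $M\times\bbS^{n_1}\times\dots\times\bbS^{n_k}$ whose restriction to $N$ is free.
\end{lemma}

\begin{proof}
Let $f$ be the characteristic function of the set of elements of order $p$ in $N$. For an isotropy subgroup $H$ we have $f[H]=p^j-1$ with $j\leq k$. Apply Lemma \ref{lem:weight} successively with $m=p^k-1,\ p^{k-1}-1,\ \dots,\ p-1$.
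\end{proof}

Let $A$ be maximal among the normal abelian subgroups of $G$ of exponent at most $p^2$, and put $B=\Omega_1(A)$. By a theorem of Alperin \cite{Al}, every element of $C_G(A)$ of order at most $p^2$ lies in $A$. Also, for $x\in A$ and $g\in C_G(B)$ we have $[x,g]^p=[x^p,g]=1$, so $C_G(B)/C_G(A)$ embeds in $\Hom(A/B,B)$. Hence
\begin{equation}\label{eq:alperin}
\Omega_1(C_G(A))=B,\qquad C_G(B)/C_G(A)\text{ is elementary abelian.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Let $s=\rk(B)$. By Lemma \ref{lem:normal}, applied to a point, $G$ acts on a product of $s$ spheres with $B$ acting freely. By \eqref{eq:alperin}, each isotropy subgroup $H$ meets $C_G(A)$ trivially, and so $H\cap C_G(B)$ is abelian. Its product with $B$ is direct, so its rank is at most $r-s$. Thus $r-s$ further spheres make $C_G(B)$ act freely.

Choose normal subgroups $1=B_0<B_1<\dots<B_s=B$ of $G$, and put $B_i=1$ for $i<0$. Define
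$$N_j=\{g\in G:\ [g,B_i]\leq B_{i-2^j}\text{ for all }i\}.$$
These subgroups are normal, $N_0=G$, and $[N_j,N_j]\leq N_{j+1}$. Moreover $N_j=C_G(B)$ when $2^j\geq s$. Suppose that $2^j<s$ and that $N_{j+1}$ already acts freely. For each isotropy subgroup $H$, the group $H\cap N_j$ is then abelian. It centralizes $B_{2^j}$ and meets it trivially, so its rank is at most $r-2^j$. Hence $r-2^j$ further spheres make $N_j$ act freely.

Put $e=\lceil\log_2r\rceil$. When we reach $N_0$, the number of spheres used is at most
$$r+\sum_{j=0}^{e-1}(r-2^j)=er+1-(2^e-r)\leq er+1.$$
If necessary, add spheres with trivial action.
\end{proof}

A character of large degree gives a better bound.

\begin{proposition}\label{pro:degree}
If $G$ has a nontrivial irreducible character of degree $|G|/p^k$, then $G$ acts freely and smoothly on a product of $k$ spheres. In particular, Conjecture \ref{conj} holds for the group $U_n$ of upper unitriangular $n\times n$ matrices over any finite field.
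\end{proposition}

\begin{proof}
Let $V$ afford the character. If $V^H\neq0$, then $\bbC[G/H]$ contains $V\oplus\bbC$, so $|H|\leq p^{k-1}$. Starting from $\bbS(V)$, apply Lemma \ref{lem:weight} with $f=1$ on $G\setminus\{1\}$ and $m=p^{k-1}-1,\dots,p-1$.

For $U_n$, put $a=\lfloor n/2\rfloor$ and $b=n-a$. The upper right $a\times b$ block is an elementary abelian normal subgroup $J$, with quotient $U_a\times U_b$. The characters of $J$ correspond to $b\times a$ matrices $\Lambda$, and $(g,h)$ fixes $\Lambda$ exactly when $\Lambda g=h\Lambda$. Define $\Lambda$ by $\Lambda e_i=e_{b+1-i}$. Then $\Lambda g=h\Lambda$ forces $g=1$ and $he_j=e_j$ for $j>b-a$. Since $b-a\leq1$, also $h=1$. So this character of $J$ induces irreducibly, and we may take $k=\rk(J)\leq\rk(U_n)$.
\end{proof}

\section{Construction in rank three}\label{sect:three}

In this section we prove Theorem \ref{thm:three}. A $p$-group $G$ of rank three has a normal subgroup isomorphic to $(\bbZ/p)^2$ \cite[Theorem 5.4.10]{G}. Choose the subgroup $A$ of \eqref{eq:alperin} to contain it, so that $B$ has rank two or three. Let $Q\leq B$ be a normal subgroup of $G$ of order $p^2$. If $|B\cap[G,G]|\leq p^2$, choose $Q$ to contain $B\cap[G,G]$. Put $C=C_G(Q)$. Then $|G:C|\leq p$, and
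\begin{equation}\label{eq:rankone}
H\cap Q=1\quad\text{implies}\quad\rk(H\cap C)\leq1.
\end{equation}
Recall that a $p$-group of rank one has a unique subgroup of order $p$.

Apply Lemma \ref{lem:normal} to $Q$, $C$ and $G$ in turn. This gives a free action on a product of $2+1+1$ spheres, which settles the exceptional case. If $Q$ is central, the last sphere is not needed.

We may therefore assume that $Z=Q\cap Z(G)$ has order $p$ and that $G$ is not exceptional. Let $M$ be a smooth $G$-sphere on which $Z$ acts freely. It suffices to lift the action to some $M\times\bbS^b$ with isotropy of rank at most one. Lemma \ref{lem:weight}, with the weight that counts elements of order $p$, then supplies the third sphere in infinitely many dimensions. The following two lemmas cover all cases.

\begin{lemma}
Such a lift exists if $p$ is odd or if $B\cap[G,G]\leq Q$.
\end{lemma}

\begin{proof}
We first show that $\Omega_1(H)$ is abelian whenever $H\cap Q=1$. For odd $p$ this holds because, by \eqref{eq:rankone}, $H$ has a cyclic subgroup of index at most $p$.

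For $p=2$, failure would give a dihedral subgroup $D\leq H$ of order $8$. By \eqref{eq:rankone}, $D\cap C=\la k\ra$ is cyclic of order $4$, and $k^2\in[G,G]\setminus Q$. If $B=Q$, then $k^2\in B$ by \eqref{eq:alperin}. If $B$ has rank three, then $k$ acts trivially on $Q$ and on $B/Q$. So $k^2$ centralizes $B$, and $k^2\in B$ because $\rk(G)=3$. Either way this contradicts $B\cap[G,G]\leq Q$.

Now let $f=p$ on $Q\setminus Z$, let $f=1$ on the elements of order $p$ outside $C$, and let $f=0$ elsewhere. With $m=p(p-1)$, this weight gives Jackson's class function (see \cite[Proposition 3.3]{K}). Suppose that $H\cap Z=1$. If $H\cap Q\neq1$, then $H\cap Q$ is central of order $p$ in $H$, so $H\leq C$ and $f[H]=m$. If $H\cap Q=1$, then $\Omega_1(H)$ is elementary abelian and meets $C$ in a group of order at most $p$. So $f[H]\leq m$, with equality if $H$ has rank two. Lemma \ref{lem:weight} completes the proof.
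\end{proof}

\begin{lemma}
Such a lift exists if $p=2$, $B$ has rank three, and $P=C_G(B)$ is abelian.
\end{lemma}

\begin{proof}
Choose $T\neq Q$ with $Z<T<B$, and put $N=C_G(T)$. Then $N\cap C=P$, so $|N:P|\leq2$. If $N=P$, put $D=T$. Otherwise let $D$ be the subgroup of elements of $P$ that are inverted by the elements of $N\setminus P$. In both cases $[N,N]\leq D$ and $D\cap B=T$.

The involutions of $P\setminus T$ lie in $B$, so they lie in a single nontrivial coset of $D$. The involutions of $N\setminus P$, if there are any, lie in one other coset. Hence $N/D$ has a linear character $\lambda$ with value $-1$ on every involution of $N\setminus T$. Put $V=\Ind_N^G\lambda$.

We claim that $V^E=0$ for every $E\cong(\bbZ/2)^2$ with $E\cap Z=1$. The diagonal action on $M\times\bbS(V)$ is then the required lift. Since our condition on $E$ is invariant under conjugation, Mackey's formula reduces the claim to showing that $E$ meets $N\setminus T$.

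This is clear if $E\cap Q\neq1$. Otherwise $E\not\leq C$ by \eqref{eq:rankone}, so $E$ is generated by involutions $g\notin C$. An involution of $\bbF_2^3$ is a transvection and $[Q,g]=Z$, so $[B,g]=Z$. Thus $E$ normalizes $T$, and therefore $E\cap N\neq1$. If $E\cap N\leq T$, then $E$ centralizes $(E\cap N)Z=T$. This gives $E=T$, which contradicts $E\cap Z=1$.
\end{proof}

\section{An obstruction for a rank three $2$-group}\label{sect:example}

From now on cohomology has coefficients in $\bbF_2$. Let $E=\la g_1,\dots,g_n\ra\cong(\bbZ/2)^n$ and $R=H^*(E)=\bbF_2[t_1,\dots,t_n]$. Supports of $R$-modules are taken in $E\otimes\overline\bbF_2$. For a finite $E$-CW-complex $F$, the localization theorem (see \cite{AP}) says:

\begin{enumerate}
\item[(L)] For $D\leq E$, the restriction $H^*_E(F)\to H^*_E(F^D)$ becomes an isomorphism after inverting the linear forms that are nonzero on $D$.
\end{enumerate}

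This is the only property of finite complexes that we use, a fact that will matter in Section \ref{sect:large}. It has three consequences when $\dim H^*(F)$ is finite.

\begin{enumerate}
\item[(a)] If $|D|=2$, then $\dim H^*(F^D)\leq\dim H^*(F)$.
\item[(b)] The support of $H^*_E(F)$ lies in the union of the subspaces $D\otimes\overline\bbF_2$ with $F^D\neq\emptyset$.
\item[(c)] If $F^D=\emptyset$ whenever $|D|=4$, then $H^i_E(F)\cong\bigoplus_{|D|=2}H^i_E(F^D)$ for large $i$.
\end{enumerate}

For (a), take $E=D$ in (L) and compare ranks. For (b), apply (L) to the smallest $D$ whose subspace contains a given point. For (c), note that by (L) and (b) the kernel and cokernel of restriction are supported at the origin, and by (a) they are finitely generated.

If $H^*(F)$ has a basis in degrees $0\leq a\leq b\leq a+b$, put
$$\delta(F)=(a+1)(b+1).$$
Put $\delta(\emptyset)=0$. Note that $\delta(F)$ does not depend on any group action. The next lemma uses the minimal models of \cite{C,AP}.

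\begin{lemma}\label{lem:koszul}
Suppose that $F\neq\emptyset$, that $\dim H^*(F)\leq4$, and that the support of $H^*_E(F)$ has codimension at least two. Then $\delta(F)$ is defined, and $H^*_E(F)\cong R/(\alpha,\beta)$ for a regular sequence $\alpha,\beta$ with $\deg\alpha\cdot\deg\beta=\delta(F)$. In particular, the codimension is exactly two.
\end{lemma}

\begin{proof}
The module $H^*_E(F)$ is the cohomology of $R\otimes C^*(F)$ with differential $1\otimes d+\sum t_i\otimes(1+g_i)$. In the derived category of $\bbF_2E$, the complex $C^*(F)$ is an iterated extension of $q=\dim H^*(F)$ shifted trivial modules. So we may replace $R\otimes C^*(F)$ by a free differential graded $R$-module with basis $u_0,\dots,u_{q-1}$, where $du_j\in\sum_{i<j}Ru_i$. The degrees $0=|u_0|\leq|u_1|\leq\cdots$ are those of a basis of $H^*(F)$. Every nonzero matrix entry of $d$ is homogeneous of positive degree.

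At a point outside the support, localization gives an exact periodic complex of free modules over a regular local ring. Such a complex splits, so the matrix of $d$ has rank $q/2$ at that point. Thus $q$ is even, and the rank cannot drop along a hypersurface. This excludes $q=2$. Hence $q=4$, and we can write
$$du_1=\alpha u_0,\qquad du_2=\beta u_0+\gamma u_1,\qquad du_3=\epsilon u_0+\zeta u_1+\eta u_2.$$
The equation $d^2=0$ gives $\alpha\gamma=\eta\gamma=0$ and $\zeta\alpha=\eta\beta$.

If $\gamma\neq0$, then $\alpha=\eta=0$, and the rank drops wherever $\beta\zeta=\gamma\epsilon$. So $\gamma=0$. The rank now drops where $\alpha=\beta=0$ and where $\zeta=\eta=0$. Each of these pairs is therefore coprime, and it follows that $\eta=\alpha$ and $\zeta=\beta$. Consequently $|u_3|=|u_1|+|u_2|$. Every cycle is homologous to a multiple of $u_0$, and the cohomology is $R/(\alpha,\beta)$. Finally, $\deg\alpha=|u_1|+1$ and $\deg\beta=|u_2|+1$.
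\end{proof}

\begin{lemma}\label{lem:borel}
Let $E\cong(\bbZ/2)^3$ and $\dim H^*(F)\leq4$. If no subgroup of order four has a fixed point, then
$$\delta(F)=\sum_{|D|=2}\delta(F^D).$$
\end{lemma}

\begin{proof}
We may assume that $F\neq\emptyset$. By (b) and Lemma \ref{lem:koszul}, $\dim H^i_E(F)=\delta(F)$ for large $i$. If $F^D\neq\emptyset$, then by (a) and (b) the same lemma applies to the action of $E/D$ on $F^D$. It gives $\dim H^*_{E/D}(F^D)=\delta(F^D)$. Since $H^*_E(F^D)\cong H^*(D)\otimes H^*_{E/D}(F^D)$, the formula follows from (c).
\end{proof}

We now construct $\Gamma$. Let
$$L=\la e\ra\times\la x\ra\times\la y\ra\cong\bbZ/4\times\bbZ/2\times\bbZ/2,\qquad c=e^2.$$
Let $P=\la h,u,v\ra$ be the central extension of $\bbZ/4\times\bbZ/4\times\bbZ/2$ by $L$ defined by
$$h^4=e,\quad u^4=x,\quad v^2=y,\qquad[h,u]=exy,\quad[u,v]=c,\quad[h,v]=1.$$
This extension exists because $(exy)^4=c^2=1$. It has order $2^9$ and class two. In particular $(huh)^j=h^ju^jh^j$ for all $j$.

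The first two rows of the following table define maps $\sigma$ and $\tau$ on $h,u,v$, and record the resulting values on $L$.
$$\begin{array}{c|ccc|ccc}
 & h&u&v&e&x&y\\ \hline
\sigma&h^{-1}&u^{-1}&vxe&ec&x&yc\\
\tau&h&(huh)^{-1}&v^{-1}&e&xc&y\\
\sigma\tau=\tau\sigma&h^{-1}&huh&v^{-1}xe^{-1}&ec&xc&yc
\end{array}$$
The map $\sigma$ fixes both $[h,u]$ and $exy$, while $\tau$ inverts both. The other relations are also preserved, so $\sigma$ and $\tau$ are endomorphisms. Substitution gives $\sigma^2=\tau^2=1$ and the third row. Define
$$\Gamma=P\rtimes\la\sigma,\tau\ra.$$
This group has order $2^{11}$.

An involution of $P$ lies in $\la h^2,u^2,v\ra\cong\bbZ/8\times\bbZ/4\times\bbZ/4$. Hence $\Omega_1(P)$ is the central subgroup $B=\la c,x,y\ra$ of $P$. A subgroup of order $2^j$ in $\la\sigma,\tau\ra$ fixes exactly $2^{3-j}$ elements of $B$. It follows that $\rk(\Gamma)=3$.

\begin{lemma}\label{lem:triples}
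For each $w\in\{x,y,xy\}$ there are $k,g\in P$ and an involution $b\in\Gamma\setminus P$ such that
$$k^2=w,\qquad[k,g]=c,\qquad bkb=k^{-1},\qquad bgb=g^{-1}.$$
\end{lemma}

\begin{proof}
Take $(k,g,b)=(u^2,h,\sigma)$, $(v,hu,\tau)$ and $(u^2v,h,\sigma\tau)$, respectively. The relations follow from the table and from $(exy)^2=c$. In particular, $\tau(hu)=u^{-1}h^{-1}$ and
$$\sigma\tau(u^2v)=h^2u^2h^2v^{-1}xe^{-1}=u^2xv^{-1}=(u^2v)^{-1}.\qedhere$$
\end{proof}

The next proposition contains Theorem \ref{thm:example}(1).

\begin{proposition}\label{pro:obstruction}
If $Y$ is a nonempty finite $\Gamma$-CW-complex with $\dim H^*(Y)\leq4$, then some subgroup isomorphic to $(\bbZ/2)^2$ has a fixed point in $Y$.
\end{proposition}

\begin{proof}
Suppose not. Then every subgroup with a fixed point is cyclic or generalized quaternion. We will show that no involution of $B$ has a fixed point. The support of $H^*_B(Y)$ then has codimension three, contrary to Lemma \ref{lem:koszul}.

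The group $\la L,\sigma,\tau\ra/\la c\ra\cong(\bbZ/2)^5$ acts on $Y^c$. A subgroup with a fixed point is a quotient of a cyclic or generalized quaternion group, so it has rank at most two. By (b), the support has codimension at least three. By (a) and Lemma \ref{lem:koszul}, $Y^c=\emptyset$.

Every other involution of $B$ is conjugate to some $w\in\{x,y,xy\}$. Take $k,g,b$ as in Lemma \ref{lem:triples}, and choose $z\in B\setminus\la c,w\ra$. Then $bzb=zc$. The element $gb$ is an involution, and it inverts $kz$, since
$$(gb)(kz)(gb)^{-1}=g(k^{-1}zc)g^{-1}=k^{-1}z.$$
So $\Gamma$ has subgroups
$$H_0=\la k,z,c\ra\cong\bbZ/4\times(\bbZ/2)^2,\qquad H_1=\la k,b,c\ra,\qquad H_2=\la kz,gb,c\ra,$$
with $H_1\cong H_2\cong D_8\times\bbZ/2$.

Each quotient $H_i/\la w\ra\cong(\bbZ/2)^3$ acts on $Y^w$. No $H_i$ has a cyclic or quaternion subgroup of order eight, so Lemma \ref{lem:borel} applies to these three actions. Only the images of cyclic subgroups of order four can contribute to the sum. From $H_1$, $H_2$ and $H_0$, respectively, we obtain
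\begin{align*}
\delta(Y^w)&=\delta(Y^k)+\delta(Y^{kc}),\\
\delta(Y^w)&=\delta(Y^{kz})+\delta(Y^{kzc}),\\
\delta(Y^w)&=\delta(Y^k)+\delta(Y^{kc})+\delta(Y^{kz})+\delta(Y^{kzc}).
\end{align*}
Thus $\delta(Y^w)=2\delta(Y^w)$, and so $Y^w=\emptyset$.
\end{proof}

\section{Free actions with one large sphere}\label{sect:large}

To prove Theorem \ref{thm:example}(2) we let $n$ tend to infinity. The limit is a tower of spaces, so we first extend Proposition \ref{pro:obstruction} to towers. We replace Smith theory by Lannes' functor $T$, as Okay and Yal\c c\i n \cite{OY} did for a single sphere.

A space is \emph{$2$-finite} if it has finitely many components, each with finitely many nonzero homotopy groups, all of them finite $2$-groups. Let $Y=(Y_m)$ be a tower of $2$-finite $\Gamma$-spaces. Replace $Y_m$ by $\Map(E\Gamma,Y_m)$, so that fixed points are homotopy fixed points. Define
$$Y^H=(Y_m^H),\qquad C^*(Y)=\colim_m C^*(Y_m).$$
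Call a tower empty if one of its terms is empty. Cohomology and equivariant cohomology of a tower are computed from $C^*(Y)$; they are the colimits of those of its terms.

\begin{lemma}\label{lem:tower}
Proposition \ref{pro:obstruction} holds for such towers.
\end{lemma}

\begin{proof}
The spaces $Y_m^H$ are $2$-finite, and their fixed points under subgroups of $N_\Gamma(H)/H$ are again homotopy fixed points. So it suffices to prove (L) for a tower $F$ of this kind, with an action of $E$ and with $\dim H^*(F)<\infty$.

For a $2$-finite space $K$ and an elementary abelian $2$-group $D$, Lannes' theorem gives $T_DH^*(K)\cong H^*(\Map(BD,K))$; see \cite{La,Mo}. Apply this to the Borel constructions $K=EE\times_EF_m$, and keep the components lying over the inclusion $D\leq E$. Since $T_D$ commutes with colimits, $H^*_E(F^D)$ is the corresponding component of $T_DH^*_E(F)$.

Dwyer and Wilkerson \cite{DW} proved the following for an unstable module with a compatible $H^*(E)$-action which is finitely generated over $H^*(E)$: the natural map to this component of $T_D$ becomes an isomorphism after inverting the linear forms that are nonzero on $D$. Applied to $H^*_E(F)$, this is (L).
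\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}(2)]
Put $S=\bbS^a\times\bbS^b$. Suppose that there are finite free $\Gamma$-complexes $X_n\simeq S\times\bbS^n$ for infinitely many $n$.

Let $K_m(X)$ be the $m$-th Postnikov section of the $m$-th stage of the Bousfield--Kan $\bbF_2$-completion tower of $X$. This construction is functorial. For a connected finite complex $X$, the spaces $K_m(X)$ are $2$-finite and $\colim_mH^*(K_m(X))=H^*(X)$ \cite[Chapter III]{BK}. For fixed $m$ and large $n$, the projection $X_n\to S$ induces a nonequivariant equivalence of the finite towers $K_m\to\dots\to K_1$.

The space of self-equivalences of such a finite tower has finitely many components and finitely many nonzero homotopy groups, all finite. Hence the finite tower carries only finitely many homotopy $\Gamma$-actions up to equivalence. By K\"onig's lemma there is a tower $Y$ of $2$-finite $\Gamma$-spaces, each initial segment of which is equivalent to that of $(K_m(X_n))$ for infinitely many $n$. The maps $H^*(Y_m)\to H^*(Y_{m'})$ have the same ranks as those for $(K_m(S))$. So $H^*(Y)\cong H^*(S)$ as graded vector spaces. By Lemma \ref{lem:tower}, some $V\cong(\bbZ/2)^2$ has a fixed point in every $Y_m$. Thus $H^*(V)$ injects into $H^*_V(Y)$, and
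\begin{equation}\label{eq:growth}
\dim H^j_V(Y)\geq j+1\quad\text{for all }j\geq0.
\end{equation}

We compare $Y$ with $X_n$ in the derived category of $\bbF_2V$. The complex $C^*(Y)$ has a bounded above resolution by finitely generated free modules, so its identity map factors through $C^*(Y_m)$ for all large $m$. Choose such an $m$ for which $H^*(K_m(S))\to H^*(S)$ is onto. Next choose $m'$ so that $H^j(Y_m)\to H^j(Y_{m'})$ has rank $\dim H^j(S)$ for all $j\leq a+b$. Finally, let $n$ be large and such that $Y$ agrees with the tower of $X_n$ up to stage $m'$.

For $j\leq a+b$, the maps from $H^j(Y_m)$ to $H^j(Y)$ and to $H^j(X_n)$ are onto and factor through $H^j(Y_{m'})$. They therefore have the same kernel. So the composite
$$C^*(Y)\to C^*(Y_m)\to C^*(X_n)$$
is an isomorphism on cohomology in degrees at most $a+b$. Its cone $\cC$ has four-dimensional cohomology, lying in degrees $n$ to $N=n+a+b$. Hence $\dim H^N_V(\cC)\leq4(a+b+1)$.

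The group $V$ acts freely on $X_n$, and $H^*(X_n)$ vanishes above degree $N$. So $H^{N+1}_V(X_n)=0$ by Smith theory, and $H^N_V(\cC)$ maps onto $H^{N+1}_V(Y)$. By \eqref{eq:growth} we get $N+2\leq4(a+b+1)$, which is false for large $n$.
\end{proof}

\end{document}
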